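\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Tar}{\mathrm{Tar}}
\newcommand{\SRev}{\mathrm{SRev}}
\newcommand{\BRev}{\mathrm{BRev}}

\title{On the Revenue of Two-Part Tariffs in the\\ Multi-Item Additive Setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much of the optimal revenue a deterministic mechanism can guarantee when a buyer has additive, independent valuations for any number of items. We prove that some two-part tariff, that is, an entry fee together with item prices, always earns more than one half of the revenue of the optimal randomized mechanism. No assumption is made on the marginal distributions. The best earlier guarantee for deterministic mechanisms was $2/5$. It came from the better of separate selling and grand bundling, which is known to be unable to reach one half. Our guarantee continues to hold under production costs. For any number of buyers, we obtain a deterministic dominant-strategy mechanism that earns more than $1/3$ of the optimal Bayesian revenue, where the earlier guarantee was $1/8$. The proofs replace the multi-dimensional problem by one-dimensional virtual valuation problems along lines.
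\end{abstract}

\section{Introduction}
This paper is about the revenue that a seller of several items gives up by declining to use lotteries. With one item and one buyer she gives up nothing, because a posted price is optimal (Myerson \cite{Mye81}). With two or more items, the optimal mechanism may need lotteries, and even a continuum of them, although the valuations are additive and independent \cite{HR15,DDT17}. It has remained open whether a deterministic mechanism can always retain half of the optimal revenue.

We answer this question in the affirmative, with a mechanism that is common in practice. In a \emph{two-part tariff}, the buyer pays a fee to enter, and may then buy any items he likes at posted prices. A warehouse club that charges for membership and again for each product is one example. An amusement park that charges at the gate and again for some rides is another. A zero fee gives separate selling, and zero prices give grand bundling.

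\subsection{Prior work}
Exact solutions are known mostly for special distributions. Daskalakis et al.\ \cite{DDT17} certify optimality through a dual problem of optimal transport. Thirumulanathan et al.\ \cite{TSN19} observed that the dual measure is hard to guess even for two uniform items and a unit-demand buyer. Extending a method of Pavlov \cite{Pav11}, they instead grouped the valuations along lines, computed a one-dimensional virtual valuation function, and placed the jumps of the allocation at the maximizers of its integral. Our argument resembles this \emph{virtual valuation method}, but addresses a worst-case question that they do not consider.

The worst-case study of simple mechanisms for an additive buyer began with Hart and Nisan \cite{HN17} and Li and Yao \cite{LY13}. Let $\Rev$, $\SRev$ and $\BRev$ denote the optimal revenues from all mechanisms, from separate selling, and from grand bundling. Babaioff et al.\ \cite{BILW20} proved that $\Rev\le 6\max(\SRev,\BRev)$. Ma and Simchi-Levi \cite{MS21} lowered the factor to $5.2$, with a version that allows production costs. Without costs, the factor was recently lowered to $3.52$ by Cai et al.\ \cite{Cai26}, to $1+\pi^2/6$ by Huang \cite{Hua26}, and to $2.5$ by Giannakopoulos and Hahn \cite{GH26}. As far as we know, $2.5$ is the best factor in the literature for any class of deterministic mechanisms.

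This line of work cannot reach the factor $2$. Rubinstein \cite{Rub16} showed that the ratio $\Rev/\max(\SRev,\BRev)$ can approach $2$. Huang \cite{Hua26} raised this lower bound to $2.11$, and Giannakopoulos and Hahn \cite{GH26} raised it to $2.19$.

Two-part tariffs have a long history of their own. Armstrong \cite{Arm99} used them to approach the optimal profit when a law of large numbers applies. For several additive buyers, Yao \cite{Yao15} obtained a constant factor with tariffs that offer each item only to its highest bidder, as in the single-item auction of Ronen \cite{Ron01}. Cai, Devanur and Weinberg \cite{CDW16} improved the factor to $8$, and we are not aware of a later improvement. See \cite{CM16,CZ17} for tariffs under more general valuations.

\subsection{Our contributions}
Our results involve the constant
\begin{equation}\label{eqn:Lambda}
\Lambda:=1+\sum_{k=1}^\infty\frac{1}{k(k+1)}\int_0^\infty\frac{dy}{(e^y-y)^k}.
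\end{equation}
Its numerical value is about $1.988$, and we prove that $\Lambda<1.998$.
\begin{enumerate}
\item[(i)] For one additive buyer with independent valuations, the optimal revenue is at most $\Lambda$ times the revenue of the best two-part tariff (Corollary \ref{cor:single}(a)). Deterministic mechanisms thus guarantee more than half of the optimal revenue. The factor is below both the upper bound $2.5$ and the lower bound $2.19$ for $\max(\SRev,\BRev)$.
\item[(ii)] The same factor holds for profit under additive production costs (Corollary \ref{cor:single}(b)). The earlier factor was $5.2$.
\item[(iii)] For any number of buyers, a deterministic dominant-strategy mechanism made of two-part tariffs is within a factor $1+\Lambda<3$ of the optimal randomized Bayesian mechanism (Theorem \ref{thm:many}). The earlier factor was $8$.
\end{enumerate}
We do not determine the exact worst-case ratios, and we do not claim that $\Lambda$ is tight. In (iii), the exact ratio for our class of mechanisms lies between $2$ and $1+\Lambda$.

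\subsection{Our method}
The revenue of a mechanism is the welfare minus the buyer's expected utility, his information rent. An upper bound on revenue therefore calls for a lower bound on the rent. In \cite{TSN19}, the rent is accumulated from the boundary of the exclusion region, and so the virtual valuation function is available only after that region has been guessed. Such a guess is not possible for arbitrary distributions. We use a whole family of nested boxes at the lower corner of the support in its place, and accumulate the growth of the average utility as the box expands. The argument then runs as follows.
\begin{itemize}
\item Each line parallel to an axis receives a virtual valuation function. It depends on the other coordinates only through one number, which we call the level.
\item The problem on each line is one-dimensional, and is solved by a price.
\item For a fixed level, the values of these problems add up to at most the mean of a certain random variable, less a multiple of its variance.
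\item Every price that could be posted for this random variable corresponds to an entry fee. If no fee earns much, then a large mean forces a large variance.
\end{itemize}

Several ingredients come from earlier work. Integrating the utility along a family of contractions goes back to Armstrong \cite{Arm96}, and indexing nested sets by their probability is the device of nested sampling \cite{Ski06}. Our rent bound can be read as a flow in the sense of \cite{CDW16}, with items ranked by quantile as in \cite{EFFTW17}. The closest revenue bounds are those in \cite{CDW16,GH26}. Bounding a truncated variance by the monopoly revenue is from \cite{LY13,BILW20}, and Lemma \ref{lem:moment} is known \cite{Car18,Cai26}. The reduction for many buyers follows \cite{Yao15,CDW16}. The new steps are the rent bound of Lemma \ref{lem:rent} and its conversion into a mean--variance bound that tariffs can match.

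Section 2 describes the model and proves the rent bound. Section 3 solves the one-dimensional problems and proves the single-buyer results. Section 4 treats many buyers, and Section 5 lists the questions that remain. Two elementary estimates are proved in the appendix.

\section{Exploring The Information Rent}
A buyer has independent nonnegative valuations $z=(z_1,\ldots,z_m)$ for $m$ items. We write $F_j(s):=\Pr(z_j\le s)$, $G_j:=1-F_j$, and $x_+:=\max(x,0)$. By adding an item of value zero if needed, we assume that $m\ge2$.

A mechanism consists of measurable functions $q:D\to[0,1]^m$ and $t:D\to\R$, the allocation and the payment, on a set $D\subseteq\R_+^m$ of probability one. We require incentive compatibility (IC) and individual rationality (IR):
\[
y\cdot q(y)-t(y)\ \ge\ \max\{0,\ y\cdot q(y')-t(y')\}\qquad\text{for all }y,y'\in D.
\]
The supremum of $\E[t(z)]$ over all such mechanisms is $\Rev$.

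\begin{definition}
A \emph{two-part tariff} is a fee $\phi\ge0$ together with prices $p\in\R_+^m$. The buyer enters if $\sum_j(z_j-p_j)_+\ge\phi$. He then pays $\phi$, and buys every item with $z_j\ge p_j$ at its price. Otherwise he receives nothing and pays nothing. The supremum of the expected revenue over all tariffs is $\Tar$.
\end{definition}

Let $\mathcal U$ be the set of convex functions $u:\R_+^m\to\R_+$ that are nondecreasing and $1$-Lipschitz in each coordinate. We write $\partial_ju$ for the right partial derivative. As a function of the $j$th coordinate, it is nondecreasing and right-continuous, with values in $[0,1]$.

Given a mechanism, define its utility function on all of $\R_+^m$ by
\[
u(x):=\max\Big\{0,\ \sup_{y\in D}\,(x\cdot q(y)-t(y))\Big\}.
\]
By IC and IR, $u$ equals the truthful utility on $D$. It is a supremum of affine functions with slopes in $[0,1]^m$, so it is finite everywhere and lies in $\mathcal U$. Moreover, $q(y)$ is a subgradient of $u$ at $y$. Thus, for $y\in D$,
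\begin{equation}\label{eqn:basic}
t(y)=y\cdot q(y)-u(y),\qquad q_j(y)\le\partial_ju(y),\qquad t(y)\ge-u(0).
\end{equation}

With one item, the rent is at least $\int_0^\infty u'(s)G(s)\,ds$. With several items we cannot simply add these expressions, since the items may share one rent. This is why bundling helps. The next lemma identifies a part of each expression that can be added.

\begin{lemma}\label{lem:rent}
Let $z$ be bounded, and let $\alpha_1,\ldots,\alpha_m>0$ have sum $1$. Then $z$ can be realized together with nonnegative random variables $L_1,\ldots,L_m$ such that
\begin{enumerate}
\item[(i)] $(L_j,z_{-j})$ is independent of $z_j$, and $\Pr(L_j>\ell)\ge1/(1+\ell)$ for all $\ell\ge0$;
\item[(ii)] for every $u\in\mathcal U$,
\begin{equation}\label{eqn:rent}
\E[u(z)]\ \ge\ \sum_{j=1}^m\E\int_0^\infty\partial_ju(s,z_{-j})\,\min\{G_j(s),\ \alpha_jL_jF_j(s)\}\,ds.
\end{equation}
\end{enumerate}
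\end{lemma}

\begin{proof}
Let $Q_j(x):=\inf\{s\ge0:F_j(s)\ge x\}$, so that $Q_j(x)\le s$ if and only if $x\le F_j(s)$. Write $z_j=Q_j(\xi_j)$, where the $\xi_j$ are independent and uniform on $(0,1)$. Define
\[
Z_j:=\max_{k\ne j}\xi_k^{1/\alpha_k},\qquad L_j:=\frac1{Z_j}-1.
\]
The pair $(L_j,z_{-j})$ is a function of $\xi_{-j}$, and $\Pr(L_j>\ell)=(1+\ell)^{-(1-\alpha_j)}$. This proves (i).

For $x\in(0,1]^m$, let $H(x):=\E[u(z)\mid\xi\le x]$ be the average utility in the box with upper corner $x$. The function $H$ is locally Lipschitz. Along the $j$th coordinate, it is an indefinite integral of
\begin{equation}\label{eqn:H}
\frac1{x_j}\,\E\big[u(Q_j(x_j),z_{-j})-u(z)\ \big|\ \xi\le x\big].
\end{equation}
These $m$ expressions are continuous at every $x$ for which each $Q_j$ is continuous at $x_j$. So $H$ is differentiable at such interior points, with partial derivatives (\ref{eqn:H}). Observe also that, when $\xi_j\le x_j$,
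\begin{equation}\label{eqn:increment}
u(Q_j(x_j),z_{-j})-u(z)=\int_0^\infty\partial_ju(s,z_{-j})\,\one(\xi_j\le F_j(s)<x_j)\,ds.
\end{equation}

Now put $M(\lambda):=H(\lambda^{\alpha_1},\ldots,\lambda^{\alpha_m})$ for $\lambda\in(0,1]$. The corresponding box has probability $\lambda$. The function $M$ is locally Lipschitz, and each $Q_j$ has at most countably many jumps. So (\ref{eqn:H}), (\ref{eqn:increment}) and the chain rule give, for all but countably many $\lambda$,
\[
M'(\lambda)=\sum_j\frac{\alpha_j}{\lambda^2}\,\E\int_0^\infty\partial_ju(s,z_{-j})\,F_j(s)\,\one\big(F_j(s)^{1/\alpha_j}<\lambda\big)\,\one(Z_j\le\lambda)\,ds.
\]
Since $u\ge0$, we have $\E[u(z)]=M(1)\ge\int_\epsilon^1M'(\lambda)\,d\lambda$ for every $\epsilon\in(0,1)$. All terms are nonnegative, so we may let $\epsilon\downarrow0$ and integrate over $\lambda$ first. We obtain
\[
\E[u(z)]\ \ge\ \sum_j\E\int_{\{s:F_j(s)>0\}}\partial_ju(s,z_{-j})\,\alpha_jF_j(s)\min\big\{F_j(s)^{-1/\alpha_j}-1,\ L_j\big\}\,ds.
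\]
For $F,\alpha\in(0,1]$, Bernoulli's inequality gives $\alpha F(F^{-1/\alpha}-1)\ge1-F$. The integrand in (\ref{eqn:rent}) vanishes where $F_j(s)=0$. This proves (ii).
\end{proof}

We call $L_j$ the \emph{level} of item $j$. The lemma can be interpreted as follows.
\begin{itemize}
\item When the other valuations are low, the level is high. Item $j$ is then charged nearly the full one-dimensional rent.
\item When some other valuation is high, the level is low. Item $j$ is then charged little, since the buyer may already be earning a rent on that other item.
\item The weight $\alpha_j$ is the share of the rent assigned to item $j$. We shall take it proportional to the monopoly revenue of the item.
\end{itemize}

\section{Exploring Virtual Valuations Along Lines}
We work in a slightly larger model, so that one theorem covers all our applications. Item $j$ has a cost $c_j\ge0$, a price floor $\beta_j\ge c_j$, and a set of eligible valuations $I_j$, which is either $[\beta_j,\infty)$ or $(\beta_j,\infty)$. Write $I_j(p):=I_j\cap[p,\infty)$. A tariff is \emph{admissible} if $p_j\ge\beta_j$ for all $j$. A buyer who enters receives item $j$ when $z_j\in I_j(p_j)$, so the choice of $I_j$ only breaks a tie. The seller's profit is
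\begin{equation}\label{eqn:profit}
\Big(\phi+\sum_j(p_j-c_j)\one(z_j\in I_j(p_j))\Big)\,\one\Big(\sum_j(z_j-p_j)_+\ge\phi\Big)\ \ge0.
\end{equation}
Let $T$ be the supremum of its expectation over admissible tariffs. The model of Section 2 has $c_j=\beta_j=0$, $I_j=\R_+$ and $T=\Tar$.

To see what Lemma \ref{lem:rent} gives, consider that model, and suppose that $z_j$ has a density $f_j$. On a line where $z_{-j}$ and $a=\alpha_jL_j$ are fixed, the allocation of item $j$ at $s$ enters the revenue bound with coefficient
\[
V_j(s;a):=sf_j(s)-\min\{G_j(s),\ aF_j(s)\}.
\]
This plays the role of the virtual valuation function $V$ of \cite{TSN19}. At $a=0$ it is the density of welfare. As $a\to\infty$ it tends, on the interior of the support, to Myerson's virtual valuation times $f_j$. As in \cite{TSN19}, the best monotone allocation jumps where $p\mapsto\int_p^\infty V_j(s;a)\,ds$ is maximized.

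This integral makes sense without a density. In the general model, define
\begin{equation}\label{eqn:Pi}
\rho_j(p):=(p-c_j)\Pr(z_j\in I_j(p)),\qquad
\Pi_j(a):=\sup_{p\ge\beta_j}\Big\{\rho_j(p)+\int_p^\infty\big(G_j(s)-aF_j(s)\big)_+\,ds\Big\}.
\end{equation}
Observe that $\Pi_j$ is nonnegative and nonincreasing.

\begin{lemma}\label{lem:line}
Let $z_j$ be bounded, let $a\ge0$, and let $g:\R_+\to[0,1]$ be nondecreasing and right-continuous. Then
\[
\E\big[(z_j-c_j)\one(z_j\in I_j)g(z_j)\big]-\int_0^\infty g(s)\min\{G_j(s),aF_j(s)\}\,ds\ \le\ \Pi_j(a).
\]
\end{lemma}

\begin{proof}
The function $g$ is a mixture, of total mass at most $1$, of the steps $\one(s\ge\pi)$ with $\pi\ge0$. The left-hand side is linear in $g$, and $\Pi_j(a)\ge0$. It thus suffices to consider one step. Put $p:=\max(\pi,\beta_j)$. The first term equals
\[
\E\big[(z_j-c_j)\one(z_j\in I_j(p))\big]=\rho_j(p)+\int_p^\infty G_j(s)\,ds.
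\]
The subtracted term is at least $\int_p^\infty\min\{G_j,aF_j\}\,ds$. The claim follows from (\ref{eqn:Pi}).
\end{proof}

We need two more facts. The first says that a random variable with a large mean and a small monopoly revenue has a large variance. It is known from robust pricing \cite{Car18}, and was applied to bundling in \cite{Cai26}.

\begin{lemma}\label{lem:moment}
Let $X\ge0$ be bounded, and let $\theta>0$ satisfy $x\Pr(X\ge x)\le\theta$ for all $x\ge0$. If $\E[X]=\theta(1+y)$ with $y\ge0$, then
\[
\Var(X)\ge2\theta^2\zeta(y),\qquad\text{where }\zeta(y):=e^y-1-y-y^2/2.
\]
\end{lemma}

\begin{lemma}\label{lem:constant}
The constant $\Lambda$ in (\ref{eqn:Lambda}) satisfies
\[
\Lambda=1+\int_0^\infty\!\!\int_0^\infty\frac{(1-\ell\zeta'(y))_+}{(1+\ell)^2}\,d\ell\,dy\ <\ 1.998.
\]
\end{lemma}

Both lemmas are proved in Appendix \ref{app:a}.

\subsection{Two-part tariffs for arbitrary independent valuations}
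The following theorem is our main result.

\begin{theorem}\label{thm:main}
Let $z_1,\ldots,z_m$ be independent and nonnegative. Every IC and IR mechanism $(q,t)$ satisfies
\begin{equation}\label{eqn:main}
\E[t(z)-c\cdot q(z)]\ \le\ \Lambda T+\sum_j\E\big[(z_j-c_j)_+\,q_j(z)\,\one(z_j\notin I_j)\big].
\end{equation}
\end{theorem}

The last sum vanishes when $I_j=[c_j,\infty)$ for all $j$. We thus have the following consequences.

\begin{corollary}\label{cor:single}
Consider one additive buyer with independent nonnegative valuations.
\begin{enumerate}
\item[(a)] We have $\Rev\le\Lambda\cdot\Tar$. In particular, if $0<\Rev<\infty$, then some two-part tariff earns more than $\Rev/2$.
\item[(b)] If supplying item $j$ costs $c_j\ge0$, then the optimal profit is at most $\Lambda$ times the optimal profit from two-part tariffs.
\end{enumerate}
\end{corollary}

\begin{remark}
Raising the valuations can lower the optimal revenue \cite{HR15}. As observed in \cite{RW18}, an approximation by monotone mechanisms limits this effect. The payment under a tariff is nondecreasing in $z$. So if $z$ has independent coordinates and $z'\ge z$ almost surely, then
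$\Rev(z)\le\Lambda\Tar(z)\le\Lambda\Tar(z')\le\Lambda\Rev(z')$.
\end{remark}

The proof of Theorem \ref{thm:main} has four steps. In the first three, the valuations are bounded.
\begin{description}
\item[Step 1:] We bound the profit by the values of the one-dimensional problems, averaged over a common level.
\item[Step 2:] For each level, we bound the sum of these values by a mean minus a variance.
\item[Step 3:] We compare this quantity with $T$ by varying the entry fee, and average over the level.
\item[Step 4:] We remove the boundedness assumption.
\end{description}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Step 1:} Let $z$ be bounded. For $u\in\mathcal U$, define
\[
J(u):=\E\Big[\sum_j(z_j-c_j)\one(z_j\in I_j)\,\partial_ju(z)-u(z)\Big].
\]
We have $z_j\ge c_j$ on $I_j$. By (\ref{eqn:basic}), inequality (\ref{eqn:main}) therefore follows once we show that $J(u)\le\Lambda T$.

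Fix positive numbers $r_j\ge\sup_{p\ge\beta_j}\rho_j(p)$, and put
\[
S:=\sum_jr_j,\qquad\alpha_j:=r_j/S,\qquad\theta:=\max(S,T).
\]
We shall prove that $J(u)\le\Lambda\theta$. Tariffs with zero fee show that $\sum_j\sup_{p\ge\beta_j}\rho_j(p)\le T$. So $\theta$ can be made arbitrarily close to $T$, and this bound suffices.

Apply Lemma \ref{lem:rent} to $\E[u(z)]$. For each $j$, condition on $(L_j,z_{-j})$, which is independent of $z_j$, and apply Lemma \ref{lem:line} with $g=\partial_ju(\cdot,z_{-j})$ and $a=\alpha_jL_j$. This gives $J(u)\le\sum_j\E[\Pi_j(\alpha_jL_j)]$. Each $\Pi_j$ is nonincreasing, and each $L_j$ stochastically dominates the distribution with density $(1+\ell)^{-2}$. Hence
\begin{equation}\label{eqn:average}
J(u)\ \le\ \int_0^\infty\sum_j\Pi_j(\alpha_j\ell)\,\frac{d\ell}{(1+\ell)^2}.
\end{equation}

{\bf Step 2:} Fix $\ell>0$ and prices $p_j\ge\beta_j$. The function $G_j-\alpha_j\ell F_j$ is nonincreasing and eventually negative. Define
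\[
k_j:=\inf\{s\ge p_j:G_j(s)\le\alpha_j\ell F_j(s)\},\qquad
Y_j:=\int_{p_j}^{k_j}\one(z_j>s)\,ds,\qquad
d_j:=\int_{p_j}^{k_j}F_j(s)\,ds.
\]
Thus $Y_j$ is the surplus $(z_j-p_j)_+$ truncated at $k_j-p_j$, and
\begin{equation}\label{eqn:trunc}
\int_{p_j}^\infty(G_j-\alpha_j\ell F_j)_+\,ds=\E[Y_j]-\alpha_j\ell d_j.
\end{equation}

We claim that $\Var(Y_j)\le2r_jd_j$. This is clear if $k_j=p_j$. Otherwise, note that $\one(z_j>s')$ and $\one(z_j>s)$ have covariance $F_j(s')G_j(s)$ for $s'\le s$. So
\[
\Var(Y_j)=2\int_{p_j}^{k_j}G_j(s)\int_{p_j}^sF_j(s')\,ds'\,ds
\ \le\ \frac{2d_j}{k_j-p_j}\int_{p_j}^{k_j}(s-p_j)G_j(s)\,ds\ \le\ 2r_jd_j.
\]
The first inequality holds because $F_j$ is nondecreasing, so that its average over $[p_j,s]$ is at most its average over $[p_j,k_j]$. The second holds because $(s-p_j)G_j(s)\le\rho_j(s)\le r_j$ for $s\ge p_j$. This proves the claim.

It follows that $\alpha_j\ell d_j\ge\ell\Var(Y_j)/(2S)$. Now define
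\[
A:=\sum_j\rho_j(p_j),\qquad X:=A+\sum_jY_j.
\]
The $Y_j$ are independent. Summing (\ref{eqn:trunc}) over the items, we get
\begin{equation}\label{eqn:meanvar}
\sum_j\Big\{\rho_j(p_j)+\int_{p_j}^\infty(G_j-\alpha_j\ell F_j)_+\,ds\Big\}\ \le\ \E[X]-\frac{\ell}{2S}\Var(X).
\end{equation}

{\bf Step 3:} We next show that
\begin{equation}\label{eqn:tail}
x\Pr(X\ge x)\le\theta\qquad\text{for all }x\ge0.
\end{equation}
For $x\le A$, this holds because $A\le S$. For $x>A$, consider the tariff with prices $p$ and fee $\phi:=x-A$, and let $B$ be the event that the buyer enters. Since $Y_j\le(z_j-p_j)_+$, the event $B$ contains $\{X\ge x\}$.

For fixed $z_{-j}$, both $\one(B)$ and $\one(z_j\in I_j(p_j))$ are nondecreasing in $z_j$. Two nondecreasing functions of one random variable have nonnegative covariance. Averaging over $z_{-j}$, we obtain
\[
\Pr\big(B\cap\{z_j\in I_j(p_j)\}\big)\ge\Pr(B)\Pr(z_j\in I_j(p_j)).
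\]
By (\ref{eqn:profit}), the tariff earns at least $(\phi+A)\Pr(B)\ge x\Pr(X\ge x)$. It earns at most $T\le\theta$, and so (\ref{eqn:tail}) holds.

If $\E[X]\le\theta$, the right-hand side of (\ref{eqn:meanvar}) is at most $\theta$. Otherwise write $\E[X]=\theta(1+y_0)$. By Lemma \ref{lem:moment} and $S\le\theta$, the right-hand side is at most
\[
\theta\big(1+y_0-\ell\zeta(y_0)\big)=\theta\Big(1+\int_0^{y_0}(1-\ell\zeta'(y))\,dy\Big).
\]
The prices were arbitrary. Taking the supremum over them, we have
\[
\sum_j\Pi_j(\alpha_j\ell)\ \le\ \theta\Big(1+\int_0^\infty(1-\ell\zeta'(y))_+\,dy\Big).
\]
Substituting in (\ref{eqn:average}) and using Lemma \ref{lem:constant}, we get $J(u)\le\Lambda\theta$. This proves (\ref{eqn:main}) for bounded valuations.

{\bf Step 4:} For general $z$, let $C_K:=\{z_j\le K\text{ for all }j\}$, with $K$ so large that $\Pr(C_K)>0$. Conditioned on $C_K$, the valuations are independent and bounded, and $(q,t)$ is still IC and IR. Let $T_K$ be the value of $T$ under the conditional distribution. The profit (\ref{eqn:profit}) is nonnegative, and so $\Pr(C_K)T_K\le T$. We apply the bounded case and multiply by $\Pr(C_K)$. This shows that $\E[(t(z)-c\cdot q(z))\one(C_K)]$ is at most the right-hand side of (\ref{eqn:main}). By (\ref{eqn:basic}), $t-c\cdot q$ is bounded below. Letting $K\to\infty$ completes the proof.
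\end{proof}

\begin{remark}
The proof also says where to look for the tariff. Consider the model of Section 2 with bounded valuations, none identically zero, and let $r_j$ be the monopoly revenue of item $j$. For $\ell>0$, let $p_j(\ell)$ attain the supremum in (\ref{eqn:Pi}) at $a=\ell r_j/S$. Such a price exists by upper semicontinuity. The proof needs only separate selling, which earns $S$, and the tariffs with prices $p(\ell)$. The guarantee thus holds within a family described by two real numbers, $\ell$ and $\phi$, whatever the number of items.
\end{remark}

\section{On Extending to Many Buyers}
Now let there be $n$ additive buyers. Buyer $i$ has valuations $z_i=(z_{i1},\ldots,z_{im})$, and all the $z_{ij}$ are independent and nonnegative. A mechanism may be randomized, and allocates each item at most once. Let $q_i(z_i)$ and $t_i(z_i)$ be the allocation and the payment of buyer $i$, averaged over the valuations of the others. The mechanism is Bayesian incentive compatible and interim individually rational if each $(q_i,t_i)$ is IC and IR in the sense of Section 2. Let $\Rev_n$ be the supremum of the revenue over these mechanisms.

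We compare $\Rev_n$ with tariffs of the kind used by Yao \cite{Yao15}. The \emph{leader} for an item is its highest bidder, with ties broken in favor of the smallest index. Put $\beta_{ij}:=\max_{k\ne i}z_{kj}$, with $\beta_{ij}:=0$ if $n=1$. Let $I_{ij}$ be the set of bids that make buyer $i$ the leader for item $j$. This set is either $[\beta_{ij},\infty)$ or $(\beta_{ij},\infty)$, and depends only on $z_{-i}$.

\begin{definition}
A \emph{lookahead tariff} offers each buyer $i$ a fee $\phi_i\ge0$ and prices $p_{ij}\ge\beta_{ij}$, all of which are functions of $z_{-i}$. The buyer enters if $\sum_j(z_{ij}-p_{ij})_+\ge\phi_i$. He then pays the fee, and buys every item $j$ for which he is the leader and $z_{ij}\ge p_{ij}$. The supremum of the revenue over lookahead tariffs is $\Tar_n$.
\end{definition}

A lookahead tariff is deterministic, and it is feasible because each item has one leader. A truthful buyer receives a best choice from a menu that does not depend on his own bids and that includes staying out. So truth telling is a dominant strategy, and his utility is never negative.

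\begin{theorem}\label{thm:many}
For any numbers of buyers and items, $\Rev_n\le(1+\Lambda)\Tar_n$, where $1+\Lambda<3$.
\end{theorem}

\begin{proof}
{\bf Step 1:} Let $T_i(z_{-i})$ be the quantity $T$ of Section 3 for buyer $i$, with zero costs, floors $\beta_{ij}$ and eligible sets $I_{ij}$. Lowering the fee and the markups $p_{ij}-\beta_{ij}$ loses no sale. So $T_i$ is also the supremum over rational fees and markups. It is therefore measurable, and nearly optimal tariffs can be selected measurably in $z_{-i}$. Hence
\[
\Tar_n=\sum_i\E[T_i(z_{-i})].
\]

{\bf Step 2:} Consider any Bayesian mechanism, and let $z'$ be an independent copy of the valuation profile. For each value of $z'_{-i}$, apply Theorem \ref{thm:main} to $(q_i,t_i)$, using the floors $\beta'_{ij}$ and the sets $I'_{ij}$ determined by $z'_{-i}$. Averaging over $z'_{-i}$, we obtain
\begin{equation}\label{eqn:buyer}
\E[t_i(z_i)]\le\Lambda\,\E[T_i(z'_{-i})]+\sum_j\E\big[q_{ij}(z_i)\,z_{ij}\,\one(z_{ij}\notin I'_{ij})\big].
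\end{equation}

{\bf Step 3:} We bound the last sum in the manner of \cite{CDW16}. Let
\[
P_j:=\sup_{s\ge0}\ s\Pr\big(\max_kz_{kj}\ge s\big).
\]
If $s\notin I'_{ij}$, then $\max_kz'_{kj}\ge s$. So $s\Pr(s\notin I'_{ij})\le P_j$ for every $s\ge0$. Since $z'$ is independent of $z_i$, the $j$th term of the sum in (\ref{eqn:buyer}) is at most $P_j\E[q_{ij}(z_i)]$. Feasibility gives $\sum_i\E[q_{ij}(z_i)]\le1$. Summing (\ref{eqn:buyer}) over the buyers, we get
\[
\Rev_n\le\Lambda\Tar_n+\sum_jP_j.
\]
Finally, fix $s_1,\ldots,s_m\ge0$, and consider the lookahead tariff with zero fees and prices $\max(s_j,\beta_{ij})$. It earns at least $s_j$ from item $j$ whenever $\max_kz_{kj}\ge s_j$. So $\sum_jP_j\le\Tar_n$, and the theorem follows.
\end{proof}

\begin{remark}
Theorem \ref{thm:many} bounds the combined gain from randomization and from Bayesian implementation. Together they raise the optimal revenue by a factor less than $3$.
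\end{remark}

\begin{remark}
The factor for lookahead tariffs cannot be below $2$, by the standard example for Ronen's auction \cite{Ron01}. Take one item and $0<\epsilon<1/2$. Buyer $1$ has value $1$. Buyer $2$ has value $1/\epsilon$ with probability $\epsilon$, and $1+\epsilon$ otherwise. A lookahead tariff collects only from buyer $2$, and so earns at most $1+\epsilon$. Offering the item to buyer $2$ at price $1/\epsilon$, and then to buyer $1$ at price $1$, earns $2-\epsilon$.
\end{remark}

\section{Conclusion and Future Work}
We showed that a two-part tariff earns more than half of the optimal revenue from an additive buyer with independent valuations. The lower bounds of $2$ and above for the better of separate selling and bundling are thus limitations of those two formats, and not of deterministic mechanisms. With any number of buyers, lookahead tariffs earn more than a third of the optimal Bayesian revenue.

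The exact worst-case ratios remain open, both for tariffs and for general deterministic mechanisms. Our analysis gives something away in at least two places. It allows a different worst case for every level $\ell$, although a single distribution must serve all levels. It also uses only the sign of the correlation between entering and buying an item. Accounting for either effect may lower $\Lambda$.

A second question is whether a deterministic dominant-strategy mechanism can guarantee half of the optimal Bayesian revenue for any number of buyers. A third is whether Lemma \ref{lem:rent}, which uses little about the set of feasible allocations, gives sharper guarantees for unit-demand and other constrained buyers.

\appendix
\section{Proofs from Section 3}\label{app:a}

\noindent{\bf Proof of Lemma \ref{lem:moment}:} By scaling, take $\theta=1$. Put $K:=e^y\ge1$. Then
\[
2K\E[X]-\E[X^2]=\int_0^\infty2(K-x)\Pr(X>x)\,dx\le\int_0^K2(K-x)\min(1,1/x)\,dx=1+2Ky.
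\]
Since $\E[X]=1+y$, this gives $\E[X^2]\ge2e^y-1$. Subtracting $(1+y)^2$, we get $\Var(X)\ge2\zeta(y)$.\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{lem:constant}:}

{\bf Step 1:} We first prove the identity. For $y>0$, put $w:=e^y-y>1$, so that $\zeta'(y)=w-1$. Then
\[
\int_0^\infty\frac{(1-\ell(w-1))_+}{(1+\ell)^2}\,d\ell=1+(w-1)\ln\Big(1-\frac1w\Big)=\sum_{k\ge1}\frac{w^{-k}}{k(k+1)}.
\]
Integrating over $y$ gives the identity. It remains to bound
\[
\Lambda-1=\sum_{k\ge1}\frac{N_k}{k(k+1)},\qquad\text{where }N_k:=\int_0^\infty(e^y-y)^{-k}\,dy.
\]

{\bf Step 2:} We bound $N_1$ and $N_2$. Expand $(e^y-y)^{-k}=e^{-ky}(1-ye^{-y})^{-k}$ in powers of $ye^{-y}$, and integrate term by term. With $b_i:=i!/i^i$, we get
\[
N_1=\sum_{i\ge1}\frac{b_i}{i},\qquad N_2=\sum_{i\ge2}b_i.
\]
For $i\ge4$, we have $b_{i+1}/b_i=(1+1/i)^{-i}\le(4/5)^4<0.41$. Therefore
\[
N_1\le1+\frac14+\frac2{27}+\frac3{128}+\frac{24/3125}{0.59}<1.361,\qquad
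N_2\le\frac12+\frac29+\frac{3/32}{0.59}<0.882<\frac{\sqrt\pi}{2}.
\]

{\bf Step 3:} We show that $N_k\le\sqrt{\pi/(2k)}$ for every $k\ge2$. The function $h(y):=\ln(e^y-y)$ is an increasing bijection of $\R_+$, and
\[
h'(y)-y=\frac{(1-y)(e^y-1-y)}{e^y-y}.
\]
So $h(y)-y^2/2$ starts at $0$, increases on $[0,1]$, and then decreases to $-\infty$. It follows that $\Delta(\tau):=h^{-1}(\tau)-\sqrt{2\tau}$ is nonpositive up to some $\tau^*$, and nonnegative afterwards. Writing $e^{-kh(y)}=k\int_{h(y)}^\infty e^{-k\tau}\,d\tau$, and similarly for $e^{-ky^2/2}$, we have
\[
N_k-\sqrt{\frac{\pi}{2k}}=\int_0^\infty\big(e^{-kh(y)}-e^{-ky^2/2}\big)\,dy=k\int_0^\infty e^{-k\tau}\Delta(\tau)\,d\tau.
\]
For $k\ge2$, the sign pattern of $\Delta$ gives
\[
\int_0^\infty e^{-k\tau}\Delta(\tau)\,d\tau\le e^{-(k-2)\tau^*}\int_0^\infty e^{-2\tau}\Delta(\tau)\,d\tau.
\]
The last integral equals $(N_2-\sqrt\pi/2)/2$, which is negative by Step 2.

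{\bf Step 4:} The function $x\mapsto x^{-3/2}(x+1)^{-1}$ is convex on $(0,\infty)$. With $v:=\sqrt{2/9}$, we thus have
\[
\sum_{k\ge5}\frac{1}{k^{3/2}(k+1)}\le\int_{9/2}^\infty\frac{dx}{x^{3/2}(x+1)}=2(v-\arctan v)\le2\Big(\frac{v^3}3-\frac{v^5}5+\frac{v^7}7\Big)<0.0621.
\]
The terms with $k=2,3,4$ are at most $0.1179$, $0.0482$ and $0.025$. So the sum over $k\ge2$ is below $0.2532$. Since $\sqrt{\pi/2}<1.2534$, we conclude that
\[
\Lambda<1+\frac{1.361}{2}+1.2534\times0.2532<1.998.
\]
This proves the lemma.\qed

\end{document}
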